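\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\B}{\mathcal B}
\newcommand{\nor}[1]{\lVert#1\rVert}
\newcommand{\scal}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Oberlin's condition and Fourier restriction]{Oberlin's affine curvature
condition and Fourier restriction to algebraic submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oberlin's affine curvature condition is necessary for scale invariant Fourier
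restriction and convolution estimates. We prove that, at the critical exponent,
it is also sufficient on semialgebraic submanifolds of every dimension and
codimension. We obtain restriction estimates on a nontrivial part of the sharp
scaling line, and convolution estimates in the optimal range, endpoints
included. The constants depend on the submanifold only through its complexity.
We also determine the quadratic submanifolds of dimension $2n$ in $\R^{3n}$
that satisfy the endpoint Stein--Tomas inequality.
\end{abstract}

\subjclass[2020]{Primary: 42B10, 44A12, 53A15}
\maketitle

\section{Introduction}

In this paper we study the extension and convolution operators
\[
\E f(z)=\int_U e^{2\pi i\scal{z}{\Gamma(\xi)}}f(\xi)\,d\mu(\xi),\qquad
\T g(x)=\int_U g(x-\Gamma(\xi))\,d\mu(\xi),
\]
where $\Gamma:U\subset\R^d\to\R^N$ parametrizes a submanifold and $\mu$ is a
measure on $U$. Either of the estimates
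\begin{align}
\nor{\E f}_{L^p(\R^N)}&\le C\nor{f}_{L^s(\mu)}, && p=s'/\alpha<\infty,
\label{restr}\\
\nor{\T g}_{L^q(\R^N)}&\le C\nor{g}_{L^p(\R^N)}, && 1/p-1/q=\alpha,
\label{conv}
\end{align}
forces \emph{Oberlin's condition}
\begin{equation}\label{ober}
\mu(\Gamma^{-1}(K))\le C|K|^\alpha\qquad
\text{for every parallelepiped }K\subset\R^N .
\end{equation}
There is a critical exponent $\alpha=d/Q$, depending only on $d$ and $N$, above
which no nonzero measure satisfies \eqref{ober}. Gressman \cite{G19} showed
that the extremal measure at this exponent is a canonical affine measure, which
generalizes affine arclength and affine surface measure. Whether \eqref{ober}
is sufficient for estimates of the above type is a question that goes back to
Oberlin \cite{O00,O03}. Here we prove that it is, at the critical exponent, for
every Nash map $\Gamma$, hence for all polynomial and rational maps, and for
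all $1\le d<N$. This is Theorem~\ref{main}. It gives \eqref{restr} whenever
$s'$ exceeds an explicit number, and \eqref{conv} for all the exponents for
which it can hold.

The restriction argument shares a disintegration step with the paper \cite{ADDM} of
Alberti, De~Mari, De~Vito and Mantovani on reproducing groups. They consider
representations in which a vector group acts by characters composed with a
nonlinear symbol $\Phi$. Once the critical set of $\Phi$ is known to be
negligible, they disintegrate Lebesgue measure along its fibres, turn an
identity for the coefficients into a condition on the fibres, and bring the
fibre over $y$ to a normal position by a group element depending on $y$. We
use the same disintegration for the symbol
$\Phi(\xi_1,\dots,\xi_k)=\Gamma(\xi_1)+\dots+\Gamma(\xi_k)$, which governs
$(\E f)^k$. In our case no group permutes the fibres. We normalize them
by a Borel field of unimodular matrices $h_y$, supplied by
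Gressman's form \cite{Gtest} of Guth's visibility lemma. Two further facts make
this work. One is a bound for a total curvature integral that is uniform over
all unimodular images of the submanifold (Theorem~\ref{total}). The other is a
sampling argument that removes the dependence of $h_y$ on the point of the
fibre (Lemma~\ref{sampling}). The outcome, Theorem~\ref{fibres}, is that after
$k$ convolutions Oberlin's inequality extends from parallelepipeds to all Borel
sets.

Our range of exponents in \eqref{restr} is not optimal, and we do not treat
values of $\alpha$ below the critical one. In one family, however, we reach the
best possible $L^2$ estimate. By Theorem~\ref{quadratic}, a quadratic
submanifold of dimension $2n$ in $\R^{3n}$ satisfies the endpoint Stein--Tomas
inequality if and only if it satisfies \eqref{ober}. This may happen even when
all of its second fundamental forms are degenerate.

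The cases $d=1$ and $d=N-1$ have a long history. For polynomial curves, the
work of Drury \cite{Dr}, Christ \cite{Ch98} and Dendrinos and Wright \cite{DW}
led to Stovall's sharp theorems \cite{St10,St16}. For hypersurfaces see
\cite{O00,O12,G13}. In these two cases larger ranges in \eqref{restr} are
known, and our gain lies in the intermediate dimensions. There, as far as we
know, scale invariant restriction estimates were available only for particular
classes, mostly quadratic ones with a condition on the determinants of the
associated forms \cite{Ch82,Mo,BL}. On the convolution side, the closest work
is due to Gressman \cite{G21,Gtest,Gsub}. He reduces endpoint estimates to a
testing integral, and verifies them for nondegenerate quadratic curvature and
in several higher order situations. Our proof of \eqref{conv} is his testing
argument, combined with Theorem~\ref{total}.

Section~\ref{known} fixes the notation and collects the results that we quote.
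Section~\ref{curv} is devoted to total curvature and to the mass of the fibres.
In Section~\ref{results} we derive the necessary conditions, prove the main
theorem and discuss quadratic symbols.

\section{Notation and known results}\label{known}

\subsection{Notation}
We fix $1\le d<N$. The Lebesgue measure of a set $F$ is $|F|$, and $p'$ is the
exponent conjugate to $p$. A parallelepiped is the image of a cube under an
invertible affine map. We denote by $\G$ the group of real $N\times N$ matrices
$h$ with $|\det h|=1$. If $L$ is a rectangular matrix, $J(L)$ is the Euclidean
norm of the list of its maximal minors. For $h\in\G$ we put
\[
J_h(\xi)=J(h\,d\Gamma(\xi)).
\]
The constants implicit in $\lesssim$, $\gtrsim$ and $\approx$ depend only on
$d$, $N$, the number $D$ introduced next, and the Lebesgue exponents.

\subsection{Nash maps}
A Nash map is a real analytic map on an open set whose graph is semialgebraic.
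It has \emph{complexity} at most $D$ if the graph is a Boolean combination of
at most $D$ polynomial equations and inequalities of degree at most $D$. No
condition is placed on the coefficients. Throughout, $U\subset\R^d$ is open and
connected and $\Gamma:U\to\R^N$ is a Nash map of complexity at most $D$. We use
the following standard facts; see \cite{BCR} for the first three and \cite{PR}
for the last.
\begin{itemize}
\item[(S1)] Sums, products, quotients and partial derivatives of Nash functions
of bounded complexity have bounded complexity on the sets where they are
defined.
\item[(S2)] If $g$ is a Nash map of bounded complexity from an open subset of
$\R^d$ to $\R^d$, each point has a bounded number of preimages at which
$\det dg\ne0$. By the area formula, $\int_R|\det dg|\lesssim1$ whenever
$g(R)\subset[-1,1]^d$.
\item[(S3)] Any $d+1$ components of $\Gamma$ satisfy a nontrivial polynomial
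relation of bounded degree.
\item[(S4)] A list of $n$ polynomials of degree at most $d$ in $v$ real
variables takes at most $C(d,v)\,n^v$ sign patterns in $\{-,0,+\}^n$.
\end{itemize}

\subsection{The affine density}
Let $\kappa\ge2$ be the least integer such that there are at least $N$
multi-indices $\beta\in\mathbb N^d$ with $1\le|\beta|\le\kappa$. A set $\B$ of
$N$ such multi-indices is \emph{initial} if it contains all those with
$1\le|\beta|<\kappa$. The number $Q=\sum_{\beta\in\B}|\beta|$ is the same for
all initial sets, and $Q>N$. From now on
\[
\alpha=\frac dQ,\qquad \gamma=\frac N{Q-N},\qquad k=\frac{N(N+1)}2+1 .
\]
For $T\in GL(d,\R)$ let $\partial_T^\beta\Gamma(\xi)$ be the derivative of
order $\beta$ of $w\mapsto\Gamma(\xi+Tw)$ at $w=0$, and set
\[
\Delta(\xi,T)=\max_{\B\text{ initial}}
\bigl|\det\bigl(\partial^\beta_T\Gamma(\xi)\bigr)_{\beta\in\B}\bigr| .
\]

\begin{definition}
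The \emph{affine density} of $\Gamma$ is
\[
\omega(\xi)=\inf_{T\in GL(d,\R)}\frac{\Delta(\xi,T)^\alpha}{|\det T|}.
\]
\end{definition}

Up to constants, this is the density of \cite{G19}. It is upper semicontinuous,
it vanishes where $d\Gamma$ has rank less than $d$, and it does not change if
$\Gamma$ is replaced by $h\Gamma$ with $h\in\G$.

\begin{remark}\label{charts}
In the definition of $\Delta(\xi,T)$ one may replace $w\mapsto\xi+Tw$ by any
local diffeomorphism $\varphi$ with $\varphi(0)=\xi$ and $d\varphi(0)=T$.
Indeed, by the chain rule each column changes by a combination of columns of
lower order, and all of these occur in the determinant.
\end{remark}

\subsection{Disintegration along the fibres}
Define the symbol
\[
\Phi:U^k\to\R^N,\qquad
\Phi(\xi_1,\dots,\xi_k)=\Gamma(\xi_1)+\dots+\Gamma(\xi_k).
\]
As in \cite[Section~2]{ADDM}, let $\nu_y$ be the Riemannian measure of the
regular part of $\Phi^{-1}(y)$ divided by $J(d\Phi)$.

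\begin{prop}\label{disint}
If $\omega\not\equiv0$, then the critical set of $\Phi$ is negligible and, for
every Borel function $\varphi\ge0$,
\[
\int_{U^k}\varphi=\int_{\R^N}\Bigl(\int\varphi\,d\nu_y\Bigr)dy .
\]
\end{prop}

\begin{proof}
At a point where $\omega>0$ the derivatives of $\Gamma$ span $\R^N$. Hence the
vectors $\partial_i\Gamma(\xi)$, with $\xi\in U$ and $1\le i\le d$, span
$\R^N$. Since $k\ge N$, the differential $d\Phi$ is onto at some point. The
analytic function $J(d\Phi)^2$ on the connected set $U^k$ is then nonzero
almost everywhere, and the coarea formula applies.
\end{proof}

\subsection{Visibility}
For a polynomial map $\pi:\R^N\to\R^c$, with $1\le c<N$, let $V_\pi$ be the set
of zeros of $\pi$ at which $d\pi$ has rank $c$, and let $\deg\pi$ be the
product of the degrees of the components of $\pi$. The following theorem is the
continuous Visibility Lemma of \cite{Gtest}, which builds on \cite{Gu,Zh}. The
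vector fields in the statement of \cite{Gtest} are the columns of $h_x^{-1}$.

\begin{theorem}[\cite{Gtest}]\label{vis}
Let $\psi\ge0$ be an integrable Borel function on $\R^N$ with bounded support.
There exist a Borel function $\tilde\psi\ge0$, equal to $\psi$ almost
everywhere, and a Borel map $x\mapsto h_x\in\G$ such that, for every polynomial
map $\pi:\R^N\to\R^c$,
\[
\int_{V_\pi}\tilde\psi(x)^{\frac{N-c}N}\,
\frac{J(d\pi(x)h_x^{-1})}{J(d\pi(x))}\,d\mathcal H^{N-c}(x)
\le C_N\deg\pi\ \nor{\psi}_1^{\frac{N-c}N}.
\]
\end{theorem}

We need it mainly for the translates of our submanifold.

\begin{lemma}\label{translates}
With $\psi$, $\tilde\psi$ and $h_x$ as above, for every $y\in\R^N$
\[
\int_U\tilde\psi(y+\Gamma(\xi))^{d/N}\,J_{h_{y+\Gamma(\xi)}}(\xi)\,d\xi
\lesssim\nor{\psi}_1^{d/N}.
\]
\end{lemma}

\begin{proof}
We may assume that some maximal minor of $d\Gamma$, say that of
$(\Gamma_1,\dots,\Gamma_d)$, is not identically zero. For $l>d$ choose a
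nonzero polynomial $\pi_l(x_1,\dots,x_d,x_l)$ of least degree vanishing on
$\Gamma(U)$. Its degree is bounded, by (S3). It involves $x_l$, because the
image of $(\Gamma_1,\dots,\Gamma_d)$ has interior points. By minimality, the
analytic function $(\partial_l\pi_l)\circ\Gamma$ is not identically zero. Put
$\pi=(\pi_{d+1},\dots,\pi_N)$. On an open subset of $U$ of full measure,
$\Gamma$ is thus a local diffeomorphism into $V_\pi$, and by (S2) it has
bounded multiplicity there.

Let $P$ be a matrix of size $(N-d)\times N$ and full rank, and let the columns
of $L$ form a basis of $\ker P$. If $PM=I$, then $|\det[L,M]|=J(L)/J(P)$.
Applying this also to $hL$, $hM$ and $Ph^{-1}$, we get
\[
J(Ph^{-1})/J(P)=J(hL)/J(L),\qquad h\in\G .
\]
Take $P=d\pi(\Gamma(\xi))$ and $L=d\Gamma(\xi)$. The claim follows from the
area formula and Theorem~\ref{vis}, applied to $\pi(\cdot-y)$.
\end{proof}

\section{Total curvature and the mass of the fibres}\label{curv}

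In this section we estimate the mass that a product set $\Omega^k$ places on
the fibres of $\Phi$. The geometric input is the following theorem.

\begin{theorem}\label{total}
For every $h\in\G$
\begin{equation}\label{eq:total}
\int_{\{\omega>0\}}\omega(\xi)^{1+\gamma}J_h(\xi)^{-\gamma}\,d\xi\lesssim1 .
\end{equation}
\end{theorem}

\begin{remark}
For a hypersurface, the integral is comparable to the total absolute Gaussian
curvature of $h\Gamma$. For a curve, it is the integral of a geometric mean of
the Frenet curvatures. The vector fields in the first step below are built in
the manner of the reverse Sobolev inequalities of \cite{G19}. Integrals of the
same kind are studied in \cite{Gsub}.
\end{remark}

\begin{proof}
Since $h\Gamma$ has bounded complexity and the same affine density as $\Gamma$,
we may take $h=I$. Write $J=J_I$, $\varrho=\omega^{1+\gamma}J^{-\gamma}$ and
$d\lambda=\varrho\,d\xi$. Let $R$ be a compact subset of $\{\omega>0\}$ and put
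$\Lambda=\lambda(R)$, which is finite. We assume $\Lambda>0$ and show that
$\Lambda\lesssim1$.

There is a subset $R_0\subset R$, with $\lambda(R_0)\gtrsim\Lambda$, on which
one and the same maximal minor of $d\Gamma$ is the largest in absolute value.
Say that it is the minor of $y=(\Gamma_1,\dots,\Gamma_d)$. Then $y$ is a local
coordinate system near each point of $R_0$. On $R_0$ we have
$|\det dy|\approx J$ and, by Cramer's rule,
$|\partial\Gamma_l/\partial y_i|\le1$ for all $i$ and $l$.

\emph{Step 1: adapted vector fields.}
Let $\U_0$ consist of the functions $\partial\Gamma_l/\partial y_i$ and
$\xi_i/\rho$, where $\rho$ is so large that the latter are bounded by $1$ on
$R$. Let $1\le j\le\kappa-1$, and suppose that we have a Borel set $R_{j-1}$,
with $\lambda(R_{j-1})\gtrsim\Lambda$, and a family $\U_{j-1}\supset\U_0$ of
Nash functions, defined near $R_{j-1}$ and bounded by $1$ on it, whose number
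and complexity are bounded.

Choose a $d$-tuple $g^j$ from $\U_{j-1}$ and a set $R'\subset R_{j-1}$, with
$\lambda(R')\gtrsim\Lambda$, on which $|\det dg^j|$ is the largest among all
$d$-tuples. It does not vanish there, because $\xi/\rho$ is a competitor. By
(S2),
\[
\int_{R'}\frac{|\det dg^j|}{\varrho}\,d\lambda\lesssim1 .
\]
Chebyshev's inequality gives $R_j\subset R'$ such that
$\lambda(R_j)\gtrsim\Lambda$ and
\begin{equation}\label{jac}
|\det dg^j|\lesssim\varrho/\Lambda\qquad\text{on }R_j .
\end{equation}
Let $X^j_i=\partial/\partial g^j_i$ be the coordinate vector fields of $g^j$.
By Cramer's rule and maximality,
\begin{equation}\label{cramer}
|X^j_iu|\le1\quad\text{on }R_j,\qquad u\in\U_{j-1}.
\end{equation}
We define $\U_j$ by adding the functions $X^j_iu$ to $\U_{j-1}$. By (S1), the
induction can continue.

\emph{Step 2: derivatives at one point.}
Fix $\xi\in R_{\kappa-1}$, and compute all vectors and derivatives at this
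point in the coordinates $y$. Let $X$ be the matrix with columns
$X^{\kappa-1}_i$, and let $\mathsf E$ be the image of the unit ball under $X$.
By \eqref{jac},
\begin{equation}\label{P}
P:=|\det X|=\frac{|\det dy|}{|\det dg^{\kappa-1}|}
\gtrsim\frac{\Lambda J}{\varrho}.
\end{equation}
For $j\le\kappa-1$ we have
$X_i^{\kappa-1}=\sum_l(X_i^{\kappa-1}g^j_l)X^j_l$, and the coefficients are
bounded by \eqref{cramer}. Thus every vector of $\mathsf E$ is a bounded
combination of $X^j_1,\dots,X^j_d$.

Let $F_j\subset\R^N$ be the span of the derivatives of $\Gamma$ of orders
$1,\dots,j$, with $F_0=\{0\}$. For $1\le j\le\kappa$, the entries of the vector
\[
X^{j-1}_{i_{j-1}}\cdots X^1_{i_1}\,\frac{\partial\Gamma}{\partial y_i}
\]
belong to $\U_{j-1}$, so they are bounded by $1$. By Leibniz's rule, this
vector is congruent modulo $F_{j-1}$ to
$d^j\Gamma(X^{j-1}_{i_{j-1}},\dots,X^1_{i_1},\partial/\partial y_i)$.
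Multilinearity now yields
\begin{equation}\label{multi}
\dist\bigl(d^j\Gamma(v_1,\dots,v_{j-1},e),F_{j-1}\bigr)\lesssim1,\qquad
v_1,\dots,v_{j-1}\in\mathsf E,\quad|e|\le1 .
\end{equation}
Let $x_1e_1,\dots,x_de_d$ be the principal semiaxes of $\mathsf E$, where the
$e_i$ are orthonormal and $x_1\cdots x_d=P$. Denote by $\partial^\beta$ the
derivatives along the $e_i$. If $|\beta|=j$ and $\beta_i>0$, then \eqref{multi}
with $e=e_i$ gives
$\dist(\partial^\beta\Gamma,F_{j-1})\lesssim x^{-\beta}x_i$. Taking the
geometric mean of these bounds with weights $\beta_i/j$, we obtain
\begin{equation}\label{dist}
\dist(\partial^\beta\Gamma,F_{|\beta|-1})\lesssim x^{-\beta(1-1/|\beta|)},
\qquad1\le|\beta|\le\kappa .
\end{equation}

\emph{Step 3: a test frame.}
Let $T$ have columns $x_i^{1-1/\kappa}e_i$, so that $|\det T|=P^{1-1/\kappa}$.
Take an initial set $\B$ and order it by increasing $|\beta|$. The columns that
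precede $\partial_T^\beta\Gamma$ span a space containing $F_{|\beta|-1}$.
Therefore \eqref{dist} implies
\[
\bigl|\det(\partial_T^\beta\Gamma)_{\beta\in\B}\bigr|
\lesssim\prod_{\beta\in\B}x^{\beta(1/|\beta|-1/\kappa)} .
\]
The factors with $|\beta|=\kappa$ are equal to $1$, and the remaining
multi-indices form a set invariant under permutations of the coordinates. Hence
all the $x_i$ appear with the same exponent, namely
\[
\frac1d\sum_{\beta\in\B}\Bigl(1-\frac{|\beta|}\kappa\Bigr)
=\frac{N-Q/\kappa}d .
\]
By Remark~\ref{charts}, applied to $\varphi(w)=y^{-1}(y(\xi)+Tw)$,
\[
\frac{\omega}{|\det dy|}\lesssim P^{(N-Q/\kappa)/Q}\,P^{-(1-1/\kappa)}
=P^{-(Q-N)/Q}=P^{-1/(1+\gamma)} .
\]
It follows that $\varrho/J=(\omega/J)^{1+\gamma}\lesssim1/P$. Together with
\eqref{P}, this proves that $\Lambda\lesssim1$.
\end{proof}

For the rest of this section $d\mu=\omega\,d\xi$, and $\Omega$ is a Borel
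subset of $\{\omega>0\}$ with $0<m=\mu(\Omega)<\infty$. For $h\in\G$ and $t>0$
put
\[
S(h,t)=\{\xi\in\Omega:J_h(\xi)\le t\,\omega(\xi)\}.
\]
Theorem~\ref{total} gives
\begin{equation}\label{sub}
\mu(S(h,t))\le C_0\,t^\gamma,\qquad C_0=C_0(d,N,D).
\end{equation}
In the application $h$ will depend on the points at which $J_h$ is evaluated,
so we must consider all the matrices $h$ at once. Define
\[
Z_t=\bigcup_{h\in\G}S(h,t)^k\subset\Omega^k .
\]
This is a Borel set, since membership is a semialgebraic condition on the
values of $d\Gamma$ and $\omega$ at the $k$ points. The next proof uses the
double sampling device of Vapnik and Chervonenkis \cite{VC}.

\begin{lemma}\label{sampling}
For every $t>0$ we have $\mu^{\otimes k}(Z_t)\lesssim m^{k-1}t^\gamma$.
\end{lemma}

\begin{proof}
Let $\mathbb P=m^{-1}\mu|_\Omega$ and $\delta=C_0t^\gamma/m$. We must show that
$\mathbb P^{\otimes k}(Z_t)\lesssim\delta$, and we may assume $\delta\le1/k$.
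Put $n=\lfloor1/\delta\rfloor\ge k$, and draw $\xi_1,\dots,\xi_n$ independently
with law $\mathbb P$.

Call \emph{trace} a set of the form $\{i:\xi_i\in S(h,t)\}$ with $h\in\G$. It
is determined by the signs of the $n$ numbers
\[
\det\bigl({}^t d\Gamma(\xi_i)\,H\,d\Gamma(\xi_i)\bigr)-t^2\omega(\xi_i)^2,
\qquad H={}^th\,h .
\]
These are polynomials of degree $d$ in the $k-1$ independent entries of the
symmetric matrix $H$. By (S4), there are $\lesssim n^{k-1}$ traces. Call a
$k$-element set $I\subset\{1,\dots,n\}$ \emph{isolated} if it lies in a trace
with at most $k+1$ elements. Each such trace contains at most $k+1$ sets $I$.
Hence, for every sample, the number of isolated sets is $\lesssim n^{k-1}$.

Now fix $I$ and condition on $(\xi_i)_{i\in I}$. If this tuple belongs to
$Z_t$, pick $h$ such that all its entries lie in $S(h,t)$. By \eqref{sub}, the
expected number of other sample points in $S(h,t)$ is at most $n\delta\le1$.
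With conditional probability at least $1/2$ there is at most one such point,
and then $I$ is isolated. Summing over $I$, we find
\[
\frac12\binom nk\,\mathbb P^{\otimes k}(Z_t)\lesssim n^{k-1},
\]
so that $\mathbb P^{\otimes k}(Z_t)\lesssim1/n\lesssim\delta$.
\end{proof}

The mass of $\Omega^k$ on the fibre over $y$ is
\[
G_\Omega(y)=\int\prod_{j=1}^k(\omega1_\Omega)(\xi_j)\,d\nu_y(\xi_1,\dots,\xi_k).
\]
By Proposition~\ref{disint}, $G_\Omega$ is the density of the image of
$(\mu|_\Omega)^{\otimes k}$ under $\Phi$. In particular,
$\nor{G_\Omega}_1=m^k$.

\begin{theorem}\label{fibres}
For every Borel set $F\subset\R^N$
\begin{equation}\label{allsets}
\int_FG_\Omega(y)\,dy\lesssim m^{k-1}|F|^\alpha .
\end{equation}
Consequently, if $1<r<1/(1-\alpha)$, then
$\nor{G_\Omega}_r\lesssim m^{k-1/(\alpha r')}$.
\end{theorem}

\begin{proof}
We may assume that $F$ is bounded and that $|F|>0$. Apply Theorem~\ref{vis} to
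$\psi=1_F$, and let $\tilde F=\{y\in F:\tilde\psi(y)=1\}$. Since
$F\setminus\tilde F$ is negligible, the left-hand side of \eqref{allsets} is
the $\mu^{\otimes k}$-measure of $W=\Omega^k\cap\Phi^{-1}(\tilde F)$.

Fix $t>0$. If $(\xi_1,\dots,\xi_k)\in W\setminus Z_t$ lies in the fibre over
$y$, then $J_{h_y}(\xi_j)>t\,\omega(\xi_j)$ for some $j$. Let $W_j$ be the
subset of $W$ on which this inequality holds. Freeze the variables $\xi_i$ with
$i\ne j$, and put $y_0=\sum_{i\neq j}\Gamma(\xi_i)$. By Lemma~\ref{translates},
the corresponding section of $W_j$ has $\mu$-measure at most
\[
\frac1t\int_U\tilde\psi(y_0+\Gamma(\xi))^{d/N}J_{h_{y_0+\Gamma(\xi)}}(\xi)\,d\xi
\lesssim\frac{|F|^{d/N}}t .
\]
Integrating over the frozen variables and using Lemma~\ref{sampling}, we obtain
\[
\mu^{\otimes k}(W)\lesssim m^{k-1}\bigl(t^\gamma+t^{-1}|F|^{d/N}\bigr).
\]
Choose $t^{1+\gamma}=|F|^{d/N}$. Since $\gamma/(1+\gamma)=N/Q$, this gives
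\eqref{allsets}.

Applying Chebyshev's inequality, and then \eqref{allsets} to the level sets of
$G_\Omega$, we get
\[
|\{G_\Omega>\tau\}|\lesssim
\min\bigl\{m^k/\tau,\ (m^{k-1}/\tau)^{1/(1-\alpha)}\bigr\}.
\]
The two bounds agree at $\tau_0=m^{k-1/\alpha}$. Integration in $\tau$ yields
$\nor{G_\Omega}_r^r\lesssim m^k\tau_0^{\,r-1}$, which is the second assertion.
\end{proof}

\section{Restriction and convolution estimates}\label{results}

In this section $\mu$ is a Radon measure on $U$, and $\alpha=d/Q$. We first
record the obstructions. They are known \cite{O00,O03,G19}, and we include the
short proofs.

\begin{prop}\label{necessary}
\begin{enumerate}[a)]
\item If \eqref{restr} or \eqref{conv} holds for one pair of exponents, then
\eqref{ober} holds.
\item If \eqref{ober} holds, then $d\mu\le C\omega\,d\xi$ for some $C$.
\item If $\mu\ne0$ and \eqref{conv} holds, then
\begin{equation}\label{range}
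\frac NQ\le\frac1p\le1-\frac{N-d}Q .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
a) Let $K_0$ be the translate of $K$ centred at the origin, and let
$\Omega\subset\Gamma^{-1}(K)$ have finite positive measure. We have
$|\E1_\Omega|\ge\mu(\Omega)/2$ on a fixed dilate of the polar body of $K_0$,
whose volume is comparable to $1/|K|$. Hence \eqref{restr} gives
$\mu(\Omega)^{1/s'}\le C|K|^{1/p}$. Similarly, $\T1_{2K_0}\ge\mu(\Omega)$ on
$K$, so that \eqref{conv} gives $\mu(\Omega)\le C|K|^{1/p-1/q}$.

b) Fix $\xi$ and $T$, and let $B$ be the unit ball of $\R^d$. By Taylor's
formula, for small $r$ each vector $\Gamma(\xi+rTw)-\Gamma(\xi)$, with
$w\in B$, is a combination with coefficients in $[-1,1]$ of the vectors
$r^{|\beta|}\partial_T^\beta\Gamma(\xi)$, $1\le|\beta|\le\kappa$, and of the
standard basis vectors multiplied by $cr^{\kappa+1}$. Here $c>0$ depends on
$\xi$ and $T$. Select $N$ of these vectors with the largest determinant. By
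Cramer's rule, $\Gamma(\xi+rTB)$ lies in a parallelepiped whose volume is at
most a dimensional constant times that determinant. Every choice other than an
initial set has determinant $O(r^{Q+1})$. Therefore
\[
\limsup_{r\to0}\frac{\mu(\xi+rTB)}{|rTB|}\le C\,\frac{\Delta(\xi,T)^\alpha}{|\det T|},
\]
with $C$ independent of $\xi$ and $T$. For $T=I$, this shows that $\mu$ is
absolutely continuous. At a Lebesgue point of its density we may take the
infimum over $T$.

c) Take a closed ball $R\subset U$ with $\mu(R)>0$. Let $g$ be the indicator of
the ball of radius $\delta$ about the origin, and $g_1$ that of the
$\delta$-neighbourhood of $\Gamma(R)$. Then $\int g_1\T g\ge c\delta^N$ and
$\nor{g_1}_1\le C\delta^{N-d}$. Letting $\delta\to0$, we see that
$N\ge N/p+(N-d)/q'$, which is the second inequality in \eqref{range}. The first
follows by duality.
\end{proof}

Our main result is that there are no other obstructions to \eqref{conv}, and
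none to \eqref{restr} when $s$ is close to $1$.

\begin{theorem}\label{main}
Let $1\le d<N$, let $\Gamma:U\to\R^N$ be a Nash map of complexity at most $D$,
and let $\mu$ be a Radon measure on $U$. With $\alpha=d/Q$, the following are
equivalent:
\begin{enumerate}[i)]
\item $\mu$ satisfies Oberlin's condition \eqref{ober};
\item $d\mu\le C\omega\,d\xi$ for some constant $C$;
\item the convolution estimate \eqref{conv} holds for every $p$ that satisfies
\eqref{range};
\item the restriction estimate \eqref{restr} holds for every $s>1$ such that
\[
s'>\Bigl(\frac{N(N+1)}2+1\Bigr)\max\{1,2\alpha\}.
\]
\end{enumerate}
For $d\mu=\omega\,d\xi$, the constants in {\rm iii)} and {\rm iv)} depend only
on $d$, $N$, $D$ and the exponents.
\end{theorem}

By Proposition~\ref{necessary}, each of iii) and iv) implies i), and i) implies
ii). It remains to prove iii) and iv) for $d\mu=\omega\,d\xi$, since both
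estimates pass to smaller measures. We treat them in turn.

\subsection{Proof of the convolution estimate}\label{sub:conv}
Let $p=Q/N$, so that $p'=1+\gamma$ and $p'/p=\gamma$. Take $g\ge0$ and a
bounded Borel function $\psi\ge0$ with bounded support, and let $\tilde\psi$
and $h_x$ be given by Theorem~\ref{vis}. For every $x$, H\"older's inequality
and Theorem~\ref{total} yield
\begin{align*}
\T g(x)&\le\Bigl(\int_Ug(x-\Gamma(\xi))^pJ_{h_x}(\xi)\,d\xi\Bigr)^{1/p}
\Bigl(\int_{\{\omega>0\}}\omega^{1+\gamma}J_{h_x}^{-\gamma}\,d\xi\Bigr)^{1/p'}\\
&\lesssim\Bigl(\int_Ug(x-\Gamma(\xi))^pJ_{h_x}(\xi)\,d\xi\Bigr)^{1/p}.
\end{align*}
Substituting $x=y+\Gamma(\xi)$ and using Lemma~\ref{translates}, we obtain
\[
\int(\T g)^p\psi^{d/N}
\lesssim\int g(y)^p\int_U\tilde\psi(y+\Gamma(\xi))^{d/N}
J_{h_{y+\Gamma(\xi)}}(\xi)\,d\xi\,dy
\lesssim\nor g_p^p\,\nor{\psi^{d/N}}_{N/d}.
\]
By duality, $\nor{(\T g)^p}_{N/(N-d)}\lesssim\nor g_p^p$. Thus $\T$ maps
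$L^{Q/N}$ into $L^{Q/(N-d)}$, which is one endpoint of \eqref{range}. The
adjoint of $\T$ is conjugate to $\T$ under $x\mapsto-x$, and this gives the
other endpoint. Interpolation proves iii).

\subsection{Proof of the restriction estimate}
Let $s$ be as in iv), let $p=s'/\alpha$, and define $r$ by $r'=p/k$. Then
$r'>\max\{1/\alpha,2\}$, that is, $1<r<2$ and $r<1/(1-\alpha)$. Suppose that
$|f|\le1_\Omega$, with $\Omega$ as in Section~\ref{curv}. By
Proposition~\ref{disint},
\[
(\E f(z))^k=\int_{\R^N}e^{2\pi i\scal zy}
\Bigl(\int\prod_{j=1}^k(\omega f)(\xi_j)\,d\nu_y\Bigr)dy,
\]
and the inner integral is dominated by $G_\Omega(y)$. The Hausdorff--Young
inequality and Theorem~\ref{fibres} give
\[
\nor{\E f}_p^k\le\nor{G_\Omega}_r\lesssim m^{k-1/(\alpha r')}=m^{k/s}.
\]
Hence $\E$ is of restricted type $(s,p)$ for every $s$ in an open interval.
Since $s\le p$, the Marcinkiewicz interpolation theorem
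\cite[Chapter~V, Theorem~3.15]{SW} gives the strong estimates on the same
interval. This proves iv) and completes the proof of Theorem~\ref{main}.
\qed

\subsection{Quadratic symbols}
Let $\Sigma$ be a space of real symmetric $d\times d$ matrices with basis
$\sigma_1,\dots,\sigma_n$, where $n\ge1$, and write
$\sigma(u)=\sum u_i\sigma_i$. Let $\mu$ be the Lebesgue measure of $\R^d$, and
take
\[
\Gamma(\xi)=\bigl(\xi,\tfrac12\scal{\sigma_1\xi}\xi,\dots,
\tfrac12\scal{\sigma_n\xi}\xi\bigr).
\]
Then $N=d+n$, $\kappa=2$ and $Q=d+2n$. The function $\E f(\cdot,u)$ is the
inverse Fourier transform of $e^{\pi i\scal{\sigma(u)\xi}\xi}f(\xi)$, which is
the metaplectic action of $\Sigma$ considered in \cite{ADDM}. By parabolic
scaling, an estimate from $L^s(\R^d)$ to $L^p(\R^N)$ can hold only if
$p=s'/\alpha$.

The space $\Sigma$ is \emph{semistable} if
\begin{equation}\label{semi}
\inf_{T\in SL(d,\R)}
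\nor{{}^tT\sigma_1T\wedge\dots\wedge{}^tT\sigma_nT}>0,
\end{equation}
where the norm is induced by the Hilbert--Schmidt norm. The determinants that
define $\Delta(\xi,T)$ are block triangular, and for $T\in SL(d,\R)$ their
maximum is comparable to the norm in \eqref{semi}. Thus $\omega$ is constant,
and it is positive exactly when $\Sigma$ is semistable. In the rest of the
paper the constants may depend on $\sigma_1,\dots,\sigma_n$.

\begin{theorem}\label{quadratic}
The operator $\E$ is bounded from $L^s(\R^d)$ to $L^p(\R^N)$ for some $s>1$ and
$p<\infty$ if and only if $\Sigma$ is semistable. If $d=2n$, this is also
equivalent to the endpoint Stein--Tomas inequality
\begin{equation}\label{ST}
\nor{\E f}_{L^4(\R^{3n})}\le C\nor f_{L^2(\R^{2n})} .
\end{equation}
\end{theorem}

The proof of \eqref{ST} passes through a transport estimate. This estimate is
an instance of the theory in \cite{G21,Gtest}, and the link between transport
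and Strichartz estimates is classical; see \cite{CP}.

\begin{proof}
The first assertion, and the necessity of semistability for \eqref{ST}, follow
from Proposition~\ref{necessary} and Theorem~\ref{main}. Assume that $\Sigma$
is semistable. We first show that
\[
\mathcal RF(x,u)=\int_{\R^d}F(x+\sigma(u)\xi,\xi)\,d\xi
\]
defines a bounded operator from $L^{Q/N}(\R^{2d})$ to $L^{Q/d}(\R^N)$.

Apply Theorem~\ref{vis} to the affine maps $\pi(x,u)=x+\sigma(u)\xi-x_0$. Here
$d\pi={}^td\Gamma(\xi)$, and $d\mathcal H^n/J(d\pi)=du$ on $V_\pi$. Writing
$h^*_z={}^th_z^{-1}$, we get for all $x_0$ and $\xi$
\[
\int_{\R^n}\tilde\psi(z)^{n/N}J_{h_z^*}(\xi)\,du\lesssim\nor\psi_1^{n/N},
\qquad z=(x_0-\sigma(u)\xi,u).
\]
Let $F\ge0$ and $a=Q/N$. As in Section~\ref{sub:conv}, H\"older's inequality
and Theorem~\ref{total} give
\[
\mathcal RF(z)^a\lesssim\int F(x+\sigma(u)\xi,\xi)^aJ_{h^*_z}(\xi)\,d\xi,
\qquad z=(x,u).
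\]
Multiplying by $\tilde\psi(z)^{n/N}$ and integrating, we find
$\int(\mathcal RF)^a\psi^{n/N}\lesssim\nor F_a^a\nor\psi_1^{n/N}$. By duality,
this is the stated bound. When $d=2n$, it says that the adjoint
\[
\mathcal R^*V(x,\xi)=\int_{\R^n}V(x-\sigma(u)\xi,u)\,du
\]
maps $L^2(\R^N)$ into $L^4(\R^{2d})$.

Now let $d=2n$, and take $f\in L^1\cap L^2$ with $\nor f_2=1$. For
$w=(\eta,\zeta)\in\R^{2d}$ put
\[
f_w(\xi)=e^{2\pi i\scal\zeta{\xi+\eta/2}}f(\xi+\eta),\qquad
A(w)=\scal{f_w}f .
\]
Then $|\scal{f_w}{f_{w'}}|=|A(w-w')|$, and $\nor A_2=1$ by Plancherel's
theorem. The Fourier transform of $|\E f(\cdot,u)|^2$ is
$\eta\mapsto A(\eta,\sigma(u)\eta)$. Hence
\begin{equation}\label{amb}
\nor{\E f}_4^4=\iint|A(\eta,\sigma(u)\eta)|^2\,d\eta\,du .
\end{equation}
Let $b(\eta,u)\ge0$ be a bounded Borel function with bounded support, and let
$\chi$ be the image of $b\,d\eta\,du$ under
$(\eta,u)\mapsto(\eta,\sigma(u)\eta)$. If $\tilde b$ is the Fourier transform
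of $b$ in $\eta$, then
\[
\hat\chi(x,\xi)=\int\tilde b(x+\sigma(u)\xi,u)\,du
=\mathcal R^*\tilde b(x,-\xi).
\]
Thus $\nor{\hat\chi}_4\lesssim\nor b_2$. If $\check\chi$ is the reflection of
$\chi$, it follows that $\chi*\check\chi$ has a density whose $L^2$ norm is
$\nor{\hat\chi}_4^2$. Choose a unimodular Borel function $\theta$ with
$\theta A=|A|$. Using the Cauchy--Schwarz inequality twice, we obtain
\begin{align*}
\Bigl(\int|A|\,d\chi\Bigr)^2
&\le\Bigl\lVert\int\theta(w)f_w\,d\chi(w)\Bigr\rVert_2^2
\le\iint|A(w-w')|\,d\chi(w)\,d\chi(w')\\
&\le\nor A_2\nor{\chi*\check\chi}_2\lesssim\nor b_2^2 .
\end{align*}
This means that $\iint|A(\eta,\sigma(u)\eta)|\,b\,d\eta\,du\lesssim\nor b_2$.
Taking the supremum over $b$ and recalling \eqref{amb}, we arrive at
\eqref{ST}.
\end{proof}

\begin{remark}\label{KN}
By the Kempf--Ness argument, $\Sigma$ is semistable whenever it has an
orthonormal basis such that $\sum\sigma_i^2$ is a multiple of the identity.
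Indeed, by polar decomposition it is enough to consider $T=e^{tH}$, with $H$
symmetric and traceless. The logarithm of the norm in \eqref{semi} is a convex
function of $t$, and its derivative at $t=0$ is
$2\operatorname{tr}(H\sum\sigma_i^2)=0$. In the notation of \cite{ADDM}, this
shows that $\Sigma_1$, $\Sigma_2$, $\Sigma_1^\perp$ and $\Sigma_2^\perp$ are
semistable. The spaces $\Sigma_3$ and $\Sigma_3^\perp$ are not, as one sees by
taking $T$ diagonal.
\end{remark}

\begin{remark}
Consider the graph of the vector product,
\[
\{(\xi,\eta,\xi\times\eta):\xi,\eta\in\R^3\}\subset\R^9 .
\]
Here $\Sigma$ consists of the matrices
$\left[\begin{smallmatrix}0&S\\{}^tS&0\end{smallmatrix}\right]$, with $S$ a
skew symmetric $3\times3$ matrix. Remark~\ref{KN} applies to the standard
basis, so \eqref{ST} holds. Nevertheless, every element of $\Sigma$ is
singular. The integrability of a negative power of $|\det\sigma|$ on the unit
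sphere of $\Sigma$, which underlies the approach of \cite{Ch82,Mo}, is
therefore not necessary for the endpoint Stein--Tomas inequality. We do not
know whether semistability implies that inequality for all $d$ and $n$.
\end{remark}

\end{document}
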